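# Counting hyperbolic components and postcritically finite maps in every degree

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kiwi and Rees counted the hyperbolic components of types II and IV for quadratic rational maps, and noted that the problem is open in degree at least 3. We give an exact combinatorial formula, in every degree, for the number of postcritically finite maps with any portrait that is not of four-point Lattès type. It counts hyperbolic components with connected Julia sets of every type. We deduce that, for portraits of fixed size and large degree, the count is asymptotic to a Hurwitz number. For bicritical maps of any degree we give closed formulas, including type III.

## 1. Results

### Previous work

Kiwi and Rees [KR] gave exact formulas for types II and IV in degree 2. Rees [Re] counted quadratic components of type III with a cycle of period 3.

In degree $d$, Gauthier, Okuyama and Vigny [GOV] found the asymptotic number of components with $2d-2$ distinct attracting cycles, as all periods tend to infinity. The leading constant is the mass of the bifurcation measure, which they evaluate for $d=2$ using [KR]. They also treat polynomials.

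Gorbovickis [G] showed that such components exist whenever a map of degree $d$ can have distinct cycles of the given periods and at most $d$ of the periods equal 1. Every polynomial portrait is realized by a polynomial [FKKPS]. I know of no earlier exact formula for rational maps of degree $d\ge3$ with arbitrary periods.

### Portraits

A *portrait* of degree $d\ge2$ is a triple $\mathcal P=(P,\sigma,e)$. Here $P$ is a finite set with $|P|\ge3$, $\sigma:P\to P$ is a map, and the integers $e_p\ge1$ satisfy $\sum_p(e_p-1)=2d-2$.

A *realization* is a rational map $f$ of degree $d$, with distinct points $(x_p)_{p\in P}$, such that $f(x_p)=x_{\sigma p}$ with local degree $e_p$. Let $N(\mathcal P)$ be the number of realizations up to conjugacy.

Call $\mathcal P$ *exceptional* if all $e_p\le2$ and some four-element set $Q\subset P$ with $\sigma(Q)\subset Q$ contains every critical value and no critical point. These portraits belong to Lattès maps, and for them $N(\mathcal P)$ can be infinite. The portrait of a hyperbolic map is never exceptional.

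### The terms of the formula

**Hurwitz numbers.** Let $g:A\to B$ be a map of finite sets with $|A|\ge3$, and let $k:A\to\mathbb Z_{>0}$. Fix an embedding $B\subset\mathbb P^1$. Let $\operatorname{Hur}(g,k)$ count rational maps, with $A$ embedded in the source, that send each $a$ to $g(a)$ with local degree $k_a$ and have no critical points outside $A$. They are counted up to isomorphism of the source.

By Riemann's existence theorem this is a count of permutations. It is zero unless $\delta=1+\frac12\sum(k_a-1)$ is an integer. In that case $\delta!\operatorname{Hur}(g,k)$ counts transitive tuples $(s_b)_{b\in B}$ in $S_\delta$ with product 1, together with a labelling of distinct cycles by $A$, where $a$ labels a $k_a$-cycle of $s_{g(a)}$ and unlabelled cycles have length 1. Put $h(\mathcal P)=\operatorname{Hur}(\sigma,e)$.

**Trees.** A *$P$-tree* is a finite tree with additional legs labelled by $P$, in which every vertex has valence at least 3. A *flag* at a vertex is an incident edge or leg. Legs are not counted as edges. Put
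$$\chi(T)=\prod_{u\in V(T)}(-1)^{\operatorname{val}u-3}(\operatorname{val}u-3)!.$$

A *type* $\tau=(S,T,F,k)$ consists of:

- two $P$-trees $S$ and $T$;
- a map $F:V(S)\to V(T)$ taking different values at adjacent vertices;
- an integer $1\le k_\epsilon\le d$ for each edge $\epsilon$ of $S$.

For legs set $k_p=e_p$. For an edge $\epsilon=vv'$, let $F(\epsilon)$ be the path from $Fv$ to $Fv'$. For a leg $p$ at $v$, let $F(p)$ be the path from $Fv$ ending with the leg $\sigma p$. The first steps of these paths define a map $F_v$ from flags at $v$ to flags at $Fv$. Define a weight and a linear map $M_\tau:\mathbb R^{E(T)}\to\mathbb R^{E(S)}$ by
$$w(\tau)=\prod_{\epsilon\in E(S)}k_\epsilon\prod_{v\in V(S)}\operatorname{Hur}(F_v,k),\qquad (M_\tau\ell)_\epsilon=\frac1{k_\epsilon}\sum_{\gamma\subset F(\epsilon)}\ell_\gamma .$$

**Volumes.** Fix an element $\infty\in P$, and let $\alpha$ range over the two-element subsets of $P\setminus\{\infty\}$. Let $\delta^T_\alpha(\ell)$ be the sum of $\ell_\gamma$ over the edges of $T$ separating both elements of $\alpha$ from $\infty$. Put
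$$L_\alpha(\ell)=\delta^T_\alpha(\ell)-\delta^S_\alpha(M_\tau\ell).$$

Fix real numbers $c_\alpha$ that are linearly independent over $\mathbb Q$, such as logarithms of distinct primes. Let $r=|E(T)|$. A set $\{\alpha_0,\dots,\alpha_r\}$ of $r+1$ pairs is a *corner* if all its members attain $\max_\alpha(L_\alpha(\ell)+c_\alpha)$ at some common $\ell\in\mathbb R^{E(T)}_{>0}$. Put
$$\operatorname{vol}(\tau)=\sum_{\text{corners}}\bigl|\det(L_{\alpha_1}-L_{\alpha_0},\dots,L_{\alpha_r}-L_{\alpha_0})\bigr|.$$
For $r=0$ this is 1.

### The theorems

**Theorem A.** *For every non-exceptional portrait of any degree,*
$$N(\mathcal P)=\sum_{\tau=(S,T,F,k)}\chi(T)\,w(\tau)\operatorname{vol}(\tau).$$

A hyperbolic component with connected Julia sets contains exactly one postcritically finite conjugacy class, its centre [Mc, Mi]. Take $P$ to be the union of the critical orbits of the centre. Then $|P|\ge3$ unless the centre is $z^{\pm d}$. So Theorem A counts these components, with critical points labelled, for every portrait of the centre.

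For example, let $\mathcal P$ consist of cycles of lengths $n_1,\dots,n_{2d-2}$, each containing one simple critical point. Then $N(\mathcal P)$ is the number of components with these exact periods in the critically marked moduli space. This is the type IV problem of [KR] in degree $d$.

The sum is finite, but it is not a closed form, and its length grows quickly with $|P|$. It nevertheless gives uniform estimates.

**Theorem B.** *For each $s\ge3$ there is a constant $C_s$ such that every non-exceptional portrait of degree $d$ with $|P|=s$ satisfies*
$$|N(\mathcal P)-h(\mathcal P)|\le \frac{C_s}{d}\,h(\mathcal P).$$
*Hence all but finitely many of the portraits on $s$ points that are realized by branched self-covers of the sphere are realized by rational maps.*

For maps of degree $d$ with exactly two critical points $\omega_1,\omega_2$, we obtain closed forms. We count conjugacy classes of triples $(f,\omega_1,\omega_2)$ with weight $1/|\mathrm{Aut}|$. The weight is $1/(d-1)$ for $z^d$, $1/(d+1)$ for $z^{-d}$, and 1 otherwise. Let $\phi$ and $\mu$ be the Euler and Möbius functions, and put
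$$\nu_1(n)=\frac{d^{n-1}-1}{d-1},\qquad \nu_q(n)=\left\lfloor\frac{(d-1)d^{n-1}}{d^q-1}\right\rfloor+\mathbf 1_{q\mid n}\quad(q\ge2),$$
$$K=(d-1)^2(d+1),\qquad \Sigma(n,m)=\frac12\sum_{q=1}^{\min(n,m)}\phi(q)\nu_q(n)\nu_q(m).$$

**Theorem C.** *Let $d\ge2$ and $n,m\ge1$.*

1. *The number of bicritical maps with $f^n\omega_1=\omega_1$ and $f^m\omega_2=\omega_2$ is*
$$(d^{n+m}-d^{n-1}-d^{m-1}+1)/K-\Sigma(n,m).$$
2. *The number with $f^n\omega_1=\omega_2$ and $f^m\omega_2=\omega_1$ is*
$$(d^n-1)(d^m-1)/K-\Sigma(n,m).$$
3. *Let $\beta(n,m)$ count the maps with $f^m\omega_2=\omega_1$ whose critical points lie in one cycle of exact period $n$. Put*
$$J(n,m)=\sum_{k\mid n}\mu(n/k)\bigl[(d^k-d)(d^m-1)/K-\Sigma(k,m)\bigr].$$
*The number of maps for which $\omega_1$ has exact period $n$, while $\omega_2$ is not periodic and first reaches $\omega_1$ at time $m$, is*
$$\begin{cases}J(n,m)-d\,\beta(n,m),&m\le n,\\ J(n,m)-d\,J(n,m-n)-(d-1)\beta(n,m),&m>n.\end{cases}$$

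Part 2 determines $\beta$ recursively. Indeed $\beta(n,m)$ depends only on $m$ modulo $n$ and vanishes if $n\mid m$. For $0<m<n$, the count in part 2 at $(n-m,m)$ equals $\sum_{k\mid n}\beta(k,m)$.

For $d=2$, parts 1 and 2 are equivalent to the two main theorems of [KR], once the weight of $z^{-2}$ is accounted for. Part 3 adds type III for all periods.

### Method

Realizations are the fixed points of Koch's Hurwitz correspondence [K]. We write them as zeros of a twisted logarithmic vector field. The main step, Proposition 2, shows that this field has no zeros at infinity.

The link between tropical Hurwitz correspondences and Thurston matrices is due to Ramadas [Ra2]. Our logarithmic treatment of the diagonal is in the spirit of [KS], and Lemma 4 is a version of the displacement rule of [FS]. Theorem C follows the Bézout strategy of [KR], including the parabolic limits they take from Stimson's thesis.

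## 2. The Hurwitz space

Let $X=M_{0,P}$, of dimension $n=|P|-3$, and let $\overline X$ be its stable-curve compactification. The stratum $X_T$ with dual tree $T$ is $\prod_u M_{0,\operatorname{val}u}$, and has Euler characteristic $\chi(T)$.

Name three elements of $P$ by $\infty,0,1$, and normalize configurations to put these elements at $\infty,0,1$. Let $H$ be the space of triples $(f,x,y)$ with $x,y\in X$, $\deg f=d$, and $f(x_p)=y_{\sigma p}$ with local degree $e_p$. The projection $\pi:H\to X$ to $y$ is a finite étale cover of degree $h(\mathcal P)$; see [K, Ra1]. The realizations are the points with $x=y$.

Take $y$ near $X_T$ and pull back the vanishing curves by $f$. Form the dual tree of the preimage, with legs at the points $x_p$. Delete branches without legs and suppress bivalent vertices, obtaining a $P$-tree $S$. The map $f$ induces $F:V(S)\to V(T)$, and its degrees on the preimage curves give $k$.

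**Lemma 1.** *This assigns a type to each point of $\pi^{-1}(y)$, and exactly $w(\tau)$ points have type $\tau$. Suppose that along an arc of type $\tau$, $y(t)$ tends to a point of $X_T$, with node-smoothing parameters vanishing to orders $\ell$. Then $x(t)$ tends to a point of $X_S$, with orders $M_\tau\ell$.*

*Proof.* Consider a region bounded by preimage curves that is an unmarked disc, a once-marked disc, or an unmarked annulus. Cap each boundary curve with a disc mapping by a power map. Since all critical points of $f$ are marked, this gives a branched cover of spheres with at most two critical points, which is topologically a power map. Consequently:

- an unmarked disc maps homeomorphically;
- the annulus corresponding to an edge $\epsilon$ covers the annulus corresponding to $F(\epsilon)$, with degree $k_\epsilon$;
- the disc corresponding to a leg $p$ covers the disc corresponding to $F(p)$, with degree $e_p$.

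Here an annulus may reduce to a single curve. In particular, the ends of an edge have different images.

Capping the piece at $v\in V(S)$ gives a cover counted by $\operatorname{Hur}(F_v,k)$. It has no automorphisms, because it has at least three marked points. Conversely, any choice of vertex covers can be assembled, with $k_\epsilon$ gluings along each edge and a unique filling of each disc. The result has degree $d$ by Riemann–Hurwitz. This gives $w(\tau)$.

The arc converges to an admissible cover [HM]. At a node of degree $k$, the target smoothing parameter is the $k$-th power of the source parameter, up to a unit. Under stabilization, the parameters along a chain multiply. This gives $M_\tau\ell$. ∎

The limiting admissible cover thus has three kinds of components. There are *vertex components*, indexed by $V(S)$. There are *chain components* along the edges and legs of $S$, on which the map is a power map. The rest form *unmarked branches*, of degree one.

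## 3. No fixed points at infinity

We use two classical theorems. Write $r(D,a)$ for the conformal radius of $D$ at $a$.

**Strebel's theorem** [S, §23]. Consider a sphere with at least three special points, of which a nonempty subset $\{a_j\}$ carries weights $b_j>0$. Among systems of disjoint simply connected domains $D_j\ni a_j$ containing no other special point, exactly one maximizes $\sum b_j\log r(D_j,a_j)$. There is a meromorphic quadratic differential equal to $-b_j(d\zeta/\zeta)^2$ on each extremal $D_j$, where $\zeta:(D_j,a_j)\to(\mathbb D,0)$ is a Riemann map. Its other poles are simple and lie at special points.

**Lavrentiev's inequality** [L]. Disjoint simply connected hyperbolic domains $D\ni a$ and $D'\ni a'$ in the sphere, with $a,a'$ finite, satisfy $r(D,a)\,r(D',a')\le|a-a'|^2$. Equality forces them to be the two sides of a circle.

**Proposition 2.** *Suppose a holomorphic arc $(f_t,x(t),y(t))$ in $H$, meromorphic at $t=0$, has $y(t)\to\overline X\setminus X$. Suppose each cross-ratio of $x(t)$, divided by the same cross-ratio of $y(t)$, tends to 1. Then $\mathcal P$ is exceptional.*

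*Proof.* The two configurations have the same stable limit $C$ and the same orders of degeneration. So the type of the arc has $S=T$, and $M_\tau\ell=\ell$ with $\ell>0$. By Perron–Frobenius there is a nonzero vector $b\ge0$ with
$$b_\gamma=\sum_{\epsilon:\ \gamma\subset F(\epsilon)}b_\epsilon/k_\epsilon. \tag{1}$$
Choose $b$ with the largest possible support. Call an edge *weighted* if $b_\epsilon>0$, and call its endpoints weighted too. If $\epsilon$ is weighted, so is every edge of $F(\epsilon)$.

**Step 1: a matching identity.** For each vertex $v$, choose three marked points in different directions from $v$. Prescribing their values defines a Möbius coordinate $z_v$ on both the source and the target sphere. Choose the values so that all special points $a_{v\epsilon}$ of the component $C_v$ are finite.

In these coordinates $f_t$ converges, outside a finite set, to a map $f_v:C_v\to C_{Fv}$. This map sends special points to special points, and all its critical points are special. Write
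$$f_v(z)=f_v(a_{v\epsilon})+A_{v\epsilon}(z-a_{v\epsilon})^{k_\epsilon}+\cdots.$$

For $v\ne v'$, the change of coordinates has the form $(z_v-\xi)(z_{v'}-\xi')=\theta_{vv'}$. Here $\xi,\xi'$ tend to the nodes of $C_v,C_{v'}$ that face each other. Superscripts $x,y$ will distinguish source and target. If $u$ lies between $v$ and $v'$, composing the two Möbius maps gives
$$|\theta_{vv'}|\sim|\theta_{vu}\theta_{uv'}|/|a-a'|^2, \tag{2}$$
where $a,a'\in C_u$ are the nodes facing $v,v'$.

For an edge $\epsilon$, the quantity $\theta_\epsilon$ is asymptotic to a cross-ratio times a constant depending only on $C$. Hence $\theta^x_\epsilon\sim\theta^y_\epsilon$.

For an edge $\epsilon=vv'$ we also have
$$|A_{v\epsilon}A_{v'\epsilon}|\,|\theta^x_\epsilon|^{k_\epsilon}\sim|\theta^y_{Fv,Fv'}|. \tag{3}$$
To see this, let $\eta$ be the value of $z_{Fv}$ where $z_{Fv'}=\infty$, and consider
$$G=(z_{Fv}\circ f_t-\eta)/(z_v-\xi)^{k_\epsilon}$$
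on the annulus $|z_v-\xi|\le r_0$, $|z_{v'}-\xi'|\le r_0$, with $r_0$ small and fixed. By the description of annuli in Lemma 1, for small $t$ the function $G$ has no zeros or poles there and has winding number zero. So $\log|G|$ has the same mean on both boundary circles. Up to $o(1)$, these means are
$$\log|A_{v\epsilon}|\qquad\text{and}\qquad\log|\theta^y_{Fv,Fv'}|-k_\epsilon\log|\theta^x_\epsilon|-\log|A_{v'\epsilon}|.$$
This proves (3).

Take logarithms in (3), expand using (2), multiply by $b_\epsilon/k_\epsilon$ and sum. By (1), the terms $\log|\theta_\gamma|$ cancel. In the limit,
$$\sum_{\epsilon=vv'}\frac{b_\epsilon}{k_\epsilon}\Bigl(\log|A_{v\epsilon}A_{v'\epsilon}|+\sum_u\log|a_{u\gamma}-a_{u\gamma'}|^2\Bigr)=0. \tag{4}$$
Here and below $u$ runs over the inner vertices of the path $F(\epsilon)$, and $\gamma,\gamma'$ are the two edges of that path at $u$.

**Step 2: invariant quadratic differentials.** Apply Strebel's theorem on each weighted $C_v$, with the positive $b_\epsilon$ as weights. We obtain domains $D_{v\epsilon}$, radii $r_{v\epsilon}$ and differentials $q_v$. Put $R=\sum b_\epsilon\log r_{v\epsilon}$, summed over weighted flags.

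Pull back by $f_v$ the domain about $f_v(a_{v\epsilon})$, and let $D'_{v\epsilon}$ be the component containing $a_{v\epsilon}$. The domain we pull back contains no critical value except possibly its centre. So the $D'_{v\epsilon}$ are disjoint discs, each containing just one special point. Their radii satisfy
$$|A_{v\epsilon}|\,(r'_{v\epsilon})^{k_\epsilon}=r_{Fv,F_v\epsilon}.$$
Put $R'=\sum b_\epsilon\log r'_{v\epsilon}$. Extremality gives $R\ge R'$. On the other hand, (1) and then (4) give
$$R-R'=\sum_{\epsilon:\,b_\epsilon>0}\frac{b_\epsilon}{k_\epsilon}\Bigl(\log|A_{v\epsilon}A_{v'\epsilon}|+\sum_u\log(r_{u\gamma}r_{u\gamma'})\Bigr)=\sum_{\epsilon:\,b_\epsilon>0}\frac{b_\epsilon}{k_\epsilon}\sum_u\log\frac{r_{u\gamma}r_{u\gamma'}}{|a_{u\gamma}-a_{u\gamma'}|^2}.$$
Each term is nonpositive by Lavrentiev's inequality. So equality holds throughout, with two consequences.

**(a)** If $u$ is an inner vertex of the image of a weighted edge, then $D_{u\gamma}$ is round. Hence $q_u$ has two double poles, no other poles, and no zeros.

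**(b)** By uniqueness, $D'_{v\epsilon}=D_{v\epsilon}$. Hence $f_v^*q_{Fv}$ is a positive multiple of $q_v$.

Writing $m(z)=\operatorname{ord}_zq_v+2$ for $z\in C_v$, we obtain from (b)
$$m(z)=\deg_z(f_v)\,m(f_vz). \tag{5}$$
The function $m$ vanishes at weighted nodes and is at least 1 elsewhere.

**Step 3: every edge is weighted.** Otherwise, since $T$ is connected, some unweighted edge $\epsilon$ has a weighted endpoint $v$. By (5), the flag $(Fv,F_v\epsilon)$ is of the same kind. Iterating, we reach a cycle of such flags, and (5) forces $k=1$ along it.

For consecutive edges $\epsilon,\epsilon'$ of this cycle,
$$\ell_\epsilon=\sum_{\gamma\subset F(\epsilon)}\ell_\gamma\ge\ell_{\epsilon'}.$$
Going round the cycle gives equality, so $F(\epsilon)=\epsilon'$. The indicator function of these edges then solves (1). This contradicts the maximality of the support of $b$.

**Step 4: conclusion.** By (5), the preimages of nodes under $f_v$ are now exactly the nodes of $C_v$. So no unmarked branch or leg chain is attached to a vertex component. In particular, $f_v$ sends each marked point $p\in C_v$ to the marked point $\sigma p$.

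By (a), the remaining chain components lie over components with only two nodes, so they carry no unmarked branches either. It follows that if $q_u$ has a zero, then only vertex components lie over $C_u$, and $\sum_{Fv=u}\deg f_v=d$.

Let $Z$ be the total number of zeros of all the $q_v$, with multiplicity. Equation (5) now gives $Z\ge dZ$, so $Z=0$. The number of simple poles is therefore $4|V(T)|-4|E(T)|=4$, and they form a set $Q\subset P$. On $P$ we have $m\in\{1,2\}$, with $Q=\{m=1\}$ and $m(p)=e_p\,m(\sigma p)$. Thus $\mathcal P$ is exceptional. ∎

We also need Thurston's transversality argument.

**Lemma 3.** *If $\mathcal P$ is not exceptional, every solution of $x=y$ in $H$ is nondegenerate.*

*Proof.* The transpose of the derivative of $y\mapsto x$ is $f_*$, acting on quadratic differentials with at most simple poles at the marked points and no other poles [DH]. Suppose $f_*q=q\ne0$. Equality in $\int|f_*q|\le\int|q|$ forces $f^*q=d\cdot q$. The last paragraph of Step 4, applied to a single sphere, shows that $\mathcal P$ is exceptional. ∎

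## 4. Proof of Theorem A

### A compactification

Let $\overline H$ be the normalization of $\overline X$ in $H$. Near a point of $X_T$, with $r=|E(T)|$, the space $X$ looks like $(\mathbb D^*)^r\times\mathbb D^{n-r}$. Its connected finite covers correspond to finite-index sublattices of $\mathbb Z^r$. So $H\subset\overline H$ is a toroidal embedding without self-intersections.

Each stratum $Z$ is finite étale over some $X_T$. It has a type $\tau$ and a cone $\mathbb R^{E(T)}_{\ge0}$ with a lattice $\Lambda_Z\subset\mathbb Z^{E(T)}$. Counting nearby sheets with Lemma 1 gives
$$\sum_{Z\text{ of type }\tau}\deg(Z/X_T)\,[\mathbb Z^{E(T)}:\Lambda_Z]=w(\tau). \tag{6}$$

For $\alpha=\{i,j\}$, consider the nowhere-vanishing regular function
$$\rho_\alpha=(x_i-x_j)/(y_i-y_j)$$
on $H$. Note that $\rho_{01}=1$. Along an arc with orders $\ell$, we have $\operatorname{ord}(y_i-y_j)=\delta^T_{ij}(\ell)-\delta^T_{01}(\ell)$, and similarly for $x$. Hence $-\operatorname{ord}\rho_\alpha=L_\alpha-L_{01}$.

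Subdivide the cone complex into unimodular cones on which $\max_\alpha L_\alpha$ is linear. By [KKMS], this gives a smooth complete variety $Y\supset H$ with simple normal crossings boundary $D$, and $Y\to\overline X$ is log étale. Write $V_\kappa$ for the closed stratum of a cone $\kappa$.

Let $W$ be the smallest divisor such that every $W+\operatorname{div}\rho_\alpha$ is effective. The coefficients of $W+\operatorname{div}\rho_\alpha$ are the values, at the primitive ray generators, of
$$B_\alpha=\max_\beta L_\beta-L_\alpha.$$
On each cone the $B_\alpha$ are nonnegative and linear, and one of them vanishes identically.

### The count as a Chern number

Since $\pi$ is étale,
$$\Theta=\sum_{p\ne\infty,0,1}(x_p-y_p)\,\partial/\partial y_p$$
is a vector field on $H$. Its zeros are the realizations, and they are nondegenerate by Lemma 3.

Cross-ratios give local coordinates on $\overline X$ adapted to the boundary. So the forms $d\log(y_i-y_j)$ generate the logarithmic cotangent bundle of $\overline X$, and hence that of $Y$. We have
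$$\langle d\log(y_i-y_j),\Theta\rangle=\rho_{ij}-1.$$
Therefore $\Theta$ extends to a regular section of $T_Y(-\log D)\otimes\mathcal O(W)$.

Near a point of $D$, choose $\beta$ with $W=-\operatorname{div}\rho_\beta$. If the section vanishes at that point, so does every $(\rho_\alpha-1)/\rho_\beta$. Taking $\alpha=\beta$ gives $\rho_\beta=1$ there, and then every $\rho_\alpha=1$ there. An arc through the point contradicts Proposition 2. So there are no zeros on $D$, and
$$N(\mathcal P)=\int_Yc_n\bigl(T_Y(-\log D)\otimes\mathcal O(W)\bigr)=\sum_{r=0}^n\int_Yc_{n-r}\bigl(T_Y(-\log D)\bigr)\,W^r. \tag{7}$$

### The powers of $W$

For a cone $\kappa$ of $Y$, define corners and $\operatorname{vol}(\kappa)$ as in §1. Use points of the relative interior of $\kappa$, and compute determinants on its primitive generators.

The choice of the $c_\alpha$ has the following consequence.

**(G)** If the functions $L_\alpha+c_\alpha$, $\alpha\in I$, agree at a point of a rational linear subspace, then the restrictions of these $L_\alpha$ to that subspace are affinely independent.

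Indeed, a rational affine relation among them would give a rational linear relation among the $c_\alpha$.

**Lemma 4.** *In rational cohomology, $W^r=\sum_{\dim\kappa=r}\operatorname{vol}(\kappa)[V_\kappa]$.*

*Proof.* The case $r=0$ is clear. Assume the formula for $r$.

Let $I$ be a corner of an $r$-dimensional cone $\kappa'$, and let $v_I$ be its contribution to $\operatorname{vol}(\kappa')$. By (G) there is a unique combination $B_I=\sum_{\alpha\in I}t_\alpha B_\alpha$, with $\sum t_\alpha=1$, that vanishes on $\kappa'$. It defines a $\mathbb Q$-divisor equivalent to $W$ whose support does not contain $V_{\kappa'}$. So the coefficient of $[V_\kappa]$ that we obtain in $W^{r+1}$ is
$$\sum_{\kappa'\text{ facet of }\kappa}\ \sum_{I\text{ corner of }\kappa'}v_I\,B_I(\mathbf e), \tag{8}$$
where $\mathbf e$ is the generator of $\kappa$ outside $\kappa'$. We must show that (8) equals $\operatorname{vol}(\kappa)$.

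The points of $\kappa$ where $\min_\alpha(B_\alpha-c_\alpha)$ is attained at least $r+1$ times form a graph. By (G), its vertices are given by the corners of $\kappa$, each with $r+2$ edges, and the corners of its facets, each with one edge.

On an edge, the minimum is attained by a set $I$ of $r+1$ indices. If the edge has direction $u$, then $B_\alpha(u)$ is the same for all $\alpha\in I$. Define the flux in direction $u$ to be
$$\operatorname{sgn}(B_\alpha(u))\,\bigl|\det(B_\alpha)_{\alpha\in I}\bigr|.$$
It changes sign with $u$. Consider the three ways an edge can end.

- *At infinity.* Here $B_\alpha(u)=0$, since all the forms are nonnegative on $\kappa$ and one is zero. The flux is zero.
- *At a corner of a facet.* Take $u$ pointing inward, with $\mathbf e$-coordinate 1. Then $B_\alpha(u)=B_I(\mathbf e)$, and the determinant has absolute value $v_I|B_I(\mathbf e)|$. The inward flux is $v_IB_I(\mathbf e)$.
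- *At a corner $I\cup\{\beta\}$ of $\kappa$.* The incoming direction satisfies $B_\beta(u)<B_\alpha(u)$. Consider the simplex with vertices $B_\beta$ and $B_\alpha$, $\alpha\in I$. The incoming flux is the normalized volume of the pyramid from the origin over its facet $I$. The sign is positive exactly when the origin and the simplex lie on the same side of that facet. So the incoming fluxes at this corner sum to the normalized volume of the simplex.

The total flux entering from the facets equals the total flux arriving at the corners of $\kappa$. This is the required identity. ∎

### Evaluation

Let $\dim\kappa=r$. The restriction of $T_Y(-\log D)$ to $V_\kappa$ is an extension of the logarithmic tangent bundle of $V_\kappa$ by a trivial bundle. By the logarithmic Gauss–Bonnet theorem,
$$\int_{V_\kappa}c_{n-r}\bigl(T_Y(-\log D)\bigr)=\chi(V_\kappa^\circ),$$
where $V_\kappa^\circ$ is the open stratum.

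Let $Z$ be the stratum of $\overline H$ whose cone is the smallest containing $\kappa$. Then $V_\kappa^\circ\to Z$ is a torus bundle, whose rank is the codimension of $\kappa$ in that cone. Its Euler characteristic is zero unless the rank is zero, and in that case it is $\deg(Z/X_T)\chi(T)$.

By (G), no corner of the cone of $Z$ lies on a wall of the subdivision. So the volumes of its full-dimensional subcones add up to $[\mathbb Z^{E(T)}:\Lambda_Z]\operatorname{vol}(\tau)$. Substituting Lemma 4 in (7) and using (6) proves Theorem A. ∎

### An example in every degree $d\ge3$

Let $|P|=4$, let $\sigma$ be a permutation, and let $2\le e_p\le d$. Put $u=\min_p\min(e_p,d+1-e_p)$. Let $j$ be the number of splittings of $P$ into two pairs that $\sigma$ preserves. Then
$$N(\mathcal P)=u\,(d+2-u-j).$$

Indeed, $h=h(\mathcal P)=u(d+1-u)$ by [LO]. If $S$ has an edge and $w(\tau)\ne0$, the three flags at each vertex have distinct images, so $T=\sigma(S)$. A vertex with legs $p,p'$ has Hurwitz number 1 if $|e_p-e_{p'}|<k<e_p+e_{p'}$ and $k+e_p+e_{p'}$ is odd, and 0 otherwise. Exactly $u$ values of $k$ work at both vertices, and each has $w=k$.

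The three pairs $\alpha$ correspond to the three one-edge trees $T_\alpha$. If $c_{\alpha_0}$ is the largest constant and $T$ has an edge, then
$$\operatorname{vol}(\tau)=\max_\alpha L_\alpha(1)-L_{\alpha_0}(1)=1-\tfrac1k\mathbf 1_{S=T}-\mathbf 1_{T=T_{\alpha_0}}+\tfrac1k\mathbf 1_{S=T_{\alpha_0}}.$$
The one-vertex tree contributes $-h$. So $N=-h+3h-ju-h+u$, as claimed. In particular, we recover the fact that no cubic map has four fixed critical points.

## 5. Proof of Theorem B

Fix $P$ and the $c_\alpha$, and write $h=h(\mathcal P)$. Implied constants depend only on these choices. We may assume $|P|\ge4$, since otherwise $N=h$.

Define $\operatorname{vol}_0(T)$ like $\operatorname{vol}(\tau)$, with $M_\tau$ replaced by zero. Apply §4 with $H=X$, $\pi$ the identity and $x$ a constant map. The field $\Theta$ then has one nondegenerate zero. It has none on the boundary, because if all $\rho_\alpha\to1$ then $y\to x$. Hence
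$$\sum_T\chi(T)\operatorname{vol}_0(T)=1. \tag{9}$$

Next we claim that
$$\operatorname{vol}(\tau)=\operatorname{vol}_0(T)+O(\|M_\tau\|). \tag{10}$$
There are finitely many choices of $S$, $T$ and a candidate corner $I$. For each, the determinant is a polynomial in the entries of $M_\tau$, which lie in $[0,1]$. If it vanishes at $M=0$, the contribution of $I$ is $O(\|M_\tau\|)$.

Otherwise, the point where the functions indexed by $I$ agree depends continuously on $M$ near 0. At $M=0$ it has no zero coordinate and no further ties, by (G). So whether $I$ is a corner does not change near $M=0$. This proves (10).

Finally we claim that, for every $T$ and every $p\in P$,
$$\sum_{\tau\text{ over }T}w(\tau)\|M_\tau\|=O(h/e_p). \tag{11}$$
Identify edges with the splittings of $P$ they define, and let $\Delta_\epsilon\subset\overline X$ be the corresponding boundary divisors. By the theory of admissible covers, $x$ extends to $\overline H\to\overline X$. By Lemma 1, the coefficient of $\Delta_\gamma$ in the effective divisor $\pi_*x^*\Delta_\epsilon$, for $\gamma\in E(T)$, is
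$$\sum_{\tau\text{ over }T}w(\tau)(M_\tau)_{\epsilon\gamma}.$$
The entry is read as zero if $\epsilon\notin E(S)$.

The cotangent class $\psi_p$ is the sum of the boundary divisors separating $p$ from any chosen pair of other points. So $\psi_p-\Delta_\epsilon$ is equivalent to an effective boundary divisor.

Also, $\pi^*\psi_{\sigma p}-e_p\,x^*\psi_p$ is $\mathbb Q$-effective; this is the comparison used in [Ra1]. Indeed, $\pi^*\psi_{\sigma p}$ is $e_p$ times the cotangent class at $p$ of the unstabilized source [I, Lemma 1.17]. That class exceeds $x^*\psi_p$ by an effective boundary divisor.

Thus $h\psi_{\sigma p}-e_p\,\pi_*x^*\Delta_\epsilon$ is $\mathbb Q$-effective. Taking degrees with respect to a fixed ample class on $\overline X$ proves (11).

Some $p$ has $e_p\ge d/|P|$, and $\sum_{\tau\text{ over }T}w(\tau)=h$. So Theorem A and (9)–(11) give $N(\mathcal P)=h+O(h/d)$.

A portrait realized by a branched cover has $h>0$. Exceptional portraits have $2d-2\le|P|$, and there are finitely many portraits on $P$ of each degree. The last assertion follows. ∎

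## 6. Proof of Theorem C

From here on, $n$ and $m$ are as in Theorem C.

### Global intersection numbers

Put $\omega_1=0$ and $\omega_2=\infty$, and lift $f$ to
$$\tilde f(U,V)=(aU^d+bV^d,\ cU^d+eV^d).$$
Under conjugation by diagonal matrices, $a,b,c,e$ have weights $(d-1,0)$, $(-1,d)$, $(d,-1)$, $(0,d-1)$.

Divide $\{(a,c)\ne0,\ (b,e)\ne0\}$ by this action, modulo its kernel of order $d-1$. The quotient is a complete toric orbifold surface. Its open subset $ae\ne bc$ is the moduli space of the triples $(f,\omega_1,\omega_2)$.

Let $\xi_1,\xi_2$ be the divisor classes of weights $(1,0),(0,1)$. From $[a][c]=[b][e]=0$ and $[a][e]=1/(d+1)$ we get
$$\xi_1\xi_2=1/K,\qquad \xi_1^2=\xi_2^2=1/(dK).$$

Write $\tilde f^n(0,1)=(P_n,Q_n)$ and $\tilde f^m(1,0)=(R_m,S_m)$. These four polynomials have classes $d^n\xi_2-\xi_1$, $(d^n-1)\xi_2$, $(d^m-1)\xi_1$ and $d^m\xi_1-\xi_2$. Hence
$$\begin{aligned}
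[P_n][S_m]&=(d^{n+m}-d^{n-1}-d^{m-1}+1)/K,\\
[Q_n][R_m]&=(d^n-1)(d^m-1)/K,\\
[P_n][R_m]&=(d^n-d^{-1})(d^m-1)/K.
\end{aligned} \tag{12}$$

On the boundary $ae=bc$, we have $\tilde f=(\alpha_1U^d+\alpha_2V^d)\,(u,v)$ with $\alpha_1\alpha_2\ne0$. The $n$-th image of either critical vector is a nonzero multiple of $(\alpha_1u^d+\alpha_2v^d)^{\nu_1(n)}(u,v)$. So boundary intersections occur only at the point $O$ where $\alpha_1u^d+\alpha_2v^d=0$ and, for the third pair, at the point $O'$ where $a=b=0$.

At $O'$ use the chart $c=e=1$, with isotropy of order $d$. There $P_n$ is $b$ times a unit, and $R_m=a^{1+d+\dots+d^{m-1}}$ on $b=0$. So $O'$ contributes $(d^m-1)/(d(d-1))$. Subtracting this from the third number in (12) leaves $(d^n-d)(d^m-1)/K$.

### The point $O$

**Lemma 5.** *Each of the three pairs has intersection number $\Sigma(n,m)$ at $O$.*

*Proof.* The point $O$ has trivial isotropy. In the chart $c=1$, $e=-1$, it is $(a,b)=(1,-1)$. Pass to the double cover
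$$a=1+\lambda_1+\lambda_2,\qquad a+b=-d\lambda_1\lambda_2,$$
which doubles the intersection number. Blow up the origin, with $\lambda_1=s\zeta$ and $\lambda_2=s$. Then
$$f(z)=1+s\bigl(1+\zeta-\zeta\,\theta(z)\bigr),\qquad \theta(z)=\frac{d\cdot s}{z^d-1}.$$

In the coordinate $u=(z-1)/s$, the limit as $s\to0$ is the Möbius map $\Gamma_\zeta(u)=1+\zeta-\zeta/u$. It satisfies $\Gamma_\zeta^j(\infty)=[j+1]/[j]$, where $[j]=1+\zeta+\dots+\zeta^{j-1}$. So for either critical point $\omega$ and generic $\zeta$,
$$z_j:=f^j(\omega)=1+s\,[j+1]/[j]+O(s^2)\qquad(j\ge1).$$

The $j$-th image of the critical vector is $(z_jV_j,V_j)$, where $V_1=\pm1$ and $V_{j+1}=V_j^d(z_j^d-1)$. By induction, both coordinates of the $n$-th image have leading term a nonzero constant times
$$s^{\nu_1(n)}\,[n]\prod_{j=1}^{n-1}[j]^{(d-1)d^{n-1-j}}.$$
So their zero curves have multiplicity $\nu_1(n)$ at the origin. Their strict transforms meet $s=0$ only at roots of unity; the point $\zeta=\infty$ is excluded by the symmetry $\lambda_1\leftrightarrow\lambda_2$. At a root of order $q\ge2$, the intersection number with $s=0$ is
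$$\mathbf 1_{q\mid n}+(d-1)\sum_{0<j<n,\ q\mid j}d^{n-1-j}=\nu_q(n).$$

Fix such a root $\zeta_0$ and put $\eta=\zeta-\zeta_0$. We show that no branch at this point is tangent to $s=0$, and that the curves belonging to the two critical points have no common tangent.

Write $f^j(z)=1+su_j$. The map $\Gamma_{\zeta_0}$ has order $q$, and $\infty$ has exact period $q$ under it. So $u_1,\dots,u_{q-1}$ and $\Psi=1/u_q$ are holomorphic functions of $(\eta,s,\theta(z))$ near the origin. Moreover $\Psi(0,0,\theta)=\theta$ and $\Psi(\eta,0,0)=[q]/[q+1]$. Therefore
$$f^q(z)=1+s/\Psi,\qquad \Psi=A\eta+Bs+\theta(z)+\text{higher terms},\qquad A\ne0.$$

Consider an arc tending to $(\eta,s)=(0,0)$ with $s\ne0$.

Suppose $s=o(\eta)$. Starting from $\theta(\omega)=O(s)$, induction gives $\theta(z_{jq})=(jA+o(1))\eta$, and $z_i\to1$ for every $i\ge1$. So $z_n\notin\{0,\infty\}$ near the limit, and no branch has this tangent direction.

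Suppose instead that $\eta/s\to t\in\mathbb C$. Away from $z^d=1$, the iterates $f,\dots,f^{q-1}$ tend to 1, and $f^q$ tends locally uniformly to the map $g$ given by
$$\frac1{g(z)-1}=At+B+\frac d{z^d-1}.$$
This map has critical points $0,\infty$ and a parabolic fixed point at 1. By Fatou's theorem, one critical point has an infinite orbit. Replace it by the other critical point if that lies on its orbit.

We obtain a critical point $\omega$, depending only on $t$, whose strict forward orbit avoids $0$, $\infty$ and $g^{-1}(1)=\{z^d=1\}$. Each $z_i$ with $i\ge1$ then has a limit outside $\{0,\infty\}$. So no curve belonging to $\omega$ has tangent direction $t$.

The two strict transforms thus have multiplicities $\nu_q(n)$ and $\nu_q(m)$ at this point, and no common tangent. By Noether's formula, the intersection number on the double cover is
$$\nu_1(n)\nu_1(m)+\sum_{q\ge2}\phi(q)\nu_q(n)\nu_q(m)=2\Sigma(n,m).\qquad∎$$

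### Interior multiplicities

At an interior intersection, follow each $\omega_i$ until it next reaches a critical point. For nearby maps, let $u_i$ be the displacement of that iterate from the critical point.

The functions $u_1,u_2$ are local orbifold coordinates. Indeed, a tangent vector killed by both differentials preserves the portrait to first order, so it is zero by Lemma 3. At $z^{\pm d}$ the $u_i$ are the critical values or their reciprocals, and the claim is immediate. Each passage from $\omega_i$ to the next critical point has the local form
$$z\mapsto u_i+z^d\cdot(\text{unit}).$$

Each of our equations therefore reads $u_i+O(|u|^2)=0$, where $\omega_i$ is the last critical point visited before the target. In parts 1 and 2 the two targets differ, so the two indices differ and the intersection is transverse. Equation (12) and Lemma 5 now prove parts 1 and 2.

The same local form shows that $P_n=0$ is smooth and reduced at these points. By Möbius inversion, $J(n,m)$ is the weighted number of zeros of $f^m(\omega_2)$, with multiplicity, on the curve where $\omega_1$ has exact period $n$. There are two kinds of zero.

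- **$\omega_2$ is not periodic.** The order is 1 at the first hitting time. The return map at $\omega_1$ is $z^d$ times a unit. So increasing $m$ by $n$ multiplies the order by $d$.
- **$\omega_2$ is periodic.** The curve is $u_2=u_1^d\cdot(\text{unit})$, with coordinate $u_1$. The order is $d$ at the first hitting time, which is less than $n$. The return map sends a point $z=O(u_1^d)$ to $u_1^{d-1}z^d$ times a unit. So increasing $m$ by $n$ changes the order from $o$ to $d\cdot o+d-1$.

Let $\mathcal N$ be the number sought in part 3. For $m\le n$ we get $J(n,m)=\mathcal N+d\,\beta(n,m)$. For $m>n$ we get
$$J(n,m)-d\,J(n,m-n)=\mathcal N+(d-1)\beta(n,m).$$
This proves Theorem C. ∎
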